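\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\nc}{\newcommand}
\nc{\BA}{\mathbb{A}} \nc{\BK}{\mathbb{K}} \nc{\BL}{\mathbb{L}}
\nc{\BP}{\mathbb{P}} \nc{\BZ}{\mathbb{Z}} \nc{\fm}{\mathfrak{m}}
\nc{\CA}{\mathcal{A}} \nc{\CE}{\mathcal{E}} \nc{\CF}{\mathcal{F}}
\nc{\CG}{\mathcal{G}} \nc{\CH}{\mathcal{H}} \nc{\CI}{\mathcal{I}}
\nc{\CJ}{\mathcal{J}} \nc{\CK}{\mathcal{K}} \nc{\CL}{\mathcal{L}}
\nc{\CM}{\mathcal{M}} \nc{\CO}{\mathcal{O}} \nc{\CQ}{\mathcal{Q}}
\nc{\CS}{\mathcal{S}} \nc{\CT}{\mathcal{T}} \nc{\CV}{\mathcal{V}}
\nc{\CW}{\mathcal{W}} \nc{\sExt}{\mathcal{E}xt}
\DeclareMathOperator{\Res}{Res} \DeclareMathOperator{\Hom}{Hom}
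\DeclareMathOperator{\Ext}{Ext} \DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\rk}{rk} \DeclareMathOperator{\Chow}{CH}
\DeclareMathOperator{\Coker}{Coker} \DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title{$W$--algebras of surfaces for all formal group laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the currents of a $W$--algebra of type $\mathfrak{gl}_r$ in algebraic cobordism, and hence for every formal group law. The ordered monomials in these $r$ currents form an integral topological basis of the algebra of all Hecke operators on rank $r$ torsion free sheaves. This algebra acts faithfully on the homology of the stack of stable sheaves on every smooth projective surface. In $K$--theory, it follows that Negu\c{t}'s relations $W_{n,k}=0$ for $k>r$ hold unconditionally, and that there are no others.
\end{abstract}

\maketitle

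\section{Introduction}

Our aim is to determine the algebra of Hecke operators which modify a torsion free sheaf of rank $r\geq 1$ at one point of a smooth surface. The ground field is algebraically closed of characteristic 0.

The starting point is the main theorem of Negu\c{t} in \cite{N4}. It concerns the integral double shuffle algebra $\CA$, with central charge $q^r$, and certain elements $W_{n,k}$ ($n\in\BZ$, $k\geq1$) of a completion of $\CA$. These satisfy the quadratic relations of \cite{AKOS,FF}, and setting $W_{n,k}=0$ for $k>r$ gives the deformed $W$--algebra $\CA_r$. Conjecture 1.1 of \cite{N4} predicts that $\CA$ acts on the $K$--theory of the moduli space of stable sheaves. Granting this, Theorem 1.2 of \emph{loc.\ cit.}\ says that the $W_{n,k}$ with $k>r$ act by 0, so that $\CA_r$ acts. One would like to know whether there are further relations, whether there are further operators, and whether the theorem is special to $K$--theory. We answer all three questions.

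Let $\Omega_*$ be algebraic cobordism and $\BL$ the Lazard ring. Fix a formal group law over a commutative ring $R$, and set:
$$
h_*=\Omega_*\otimes_\BL R,\qquad \BK=R[[\tau_1,\tau_2]],\qquad \fm=(\tau_1,\tau_2)\subset\BK
$$
The additive law gives Chow groups, the multiplicative law gives the $K$--theory of coherent sheaves, and elliptic curves give elliptic theories. The symbols $\tau_1,\tau_2$ act as the Chern classes of the tangent plane at the point of modification.

By a Hecke operator we mean \emph{any} natural rule which turns a homology class on a family of rank $r$ sheaves into a class on a family of their modifications at a marked point (Definition \ref{def:hecke}). These rules form an algebra $\CH_r=\bigoplus_{n}\CH_{r,n}$, graded by the amount by which they lower $c_2$. In \eqref{eqn:def w} we define explicit elements $w_{n,k}\in\CH_{r,n}$ for all $k\geq 1$.

\begin{theorem}\label{thm:vanish}
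For every formal group law, $w_{n,k}=0$ whenever $k>r$.
\end{theorem}

An \textbf{ordered monomial} is a product $w_\mu=w_{n_1,k_1}\cdots w_{n_s,k_s}$ with $1\leq k_i\leq r$ and $(n_1,k_1)\leq\dots\leq(n_s,k_s)$ lexicographically. Its degree is $\sum n_i$.

\begin{theorem}\label{thm:pbw}
Every Hecke operator is, in exactly one way, a series in the ordered monomials:
$$
\CH_{r,n}=\prod_{\deg w_\mu=n}\BK\cdot w_\mu
$$
For all $a,a'\in\CH_r$ we have $aa'-a'a=\tau_2\{a,a'\}$ for a unique $\{a,a'\}\in\CH_r$.
\end{theorem}

Now let $S$ be any smooth projective surface, with an ample divisor $H$ and a divisor class $c_1$. Let $\CM$ be the stack of slope stable, of slope semistable, or of all torsion free sheaves with invariants $(r,c_1)$. Its homology groups are:
\begin{equation}\label{eqn:homology}
h_{\CM\times S^i}=\varinjlim_{T\to\CM\times S^i}h_*(T)
\end{equation}
where $T$ runs over projective schemes. For a disjoint union of projective schemes, this formula gives the usual direct sum. Write $\Delta$ for the diagonal of $S\times S$.

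\begin{theorem}\label{thm:action}
(a) The algebra $\CH_r$ acts on $h_\CM$ in the sense of \cite{N4}. That is, there is a $\BK$--linear map $\Phi:\CH_r\to\Hom(h_\CM,h_{\CM\times S})$ which sends $1$ to the pull-back and satisfies:
$$
\Phi(aa')=\Delta^*\,\Phi(a)\Phi(a'),\qquad [\Phi(a),\Phi(a')]=\Delta_*\,\Phi(\{a,a'\})
$$
where $a$ and $a'$ use the first and second factor of $S\times S$, respectively.

(b) The action is faithful: a series $\sum_{\deg w_\mu=n}a_\mu\Phi(w_\mu)$ with coefficients $a_\mu\in h_*(S)$ vanishes only if all $a_\mu=0$.
\end{theorem}

No smoothness or coprimality is assumed, and no integer is inverted. Part (a) also holds in the setting of \cite{N4}, namely for a fine moduli space equipped with universal sheaves that are compatible with Hecke modifications. Part (b) needs the stack: in Chow groups, $w_{0,1}$ is minus the first Chern class, so it vanishes on Hilbert schemes.

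\begin{corollary}\label{cor:k}
Let $h$ be $K$--theory with integer coefficients.

(a) Conjecture 1.1 of \cite{N4} holds, so $\CA_r$ acts on $K_\CM$ for every $S$.

(b) There is a homomorphism $\CA_r\to\CH_r$ with dense image.

(c) Let $\CM$ be one of the stacks above. Consider a sum $\sum a_vW_v$, where $a_v\in K_S$ and the $W_v=W_{n_1,k_1}\cdots W_{n_s,k_s}$ are the slope ordered products of \cite{N4}, with $\sum n_i$ fixed and $\sum k_i$ bounded. It acts by 0 on $K_\CM$ if and only if $a_v=0$ whenever all $k_i\leq r$.
\end{corollary}

The subject begins with the Heisenberg actions of Nakajima, Grojnowski and Baranovsky \cite{Nak,G,Ba}. For the plane, $W$--algebras were realized in cohomology in \cite{MO,SV} and in $K$--theory in \cite{N2}. Negu\c{t} \cite{N5} proved part (a) of the Corollary with rational coefficients, when $\gcd(r,c_1\cdot H)=1$ and either $\omega_S\cong\CO_S$ or $c_1(\omega_S)\cdot H<0$. Under the same hypotheses, the relations between length one operators are treated in \cite{N6}, including in elliptic cohomology, and in \cite{P}. Mellit, Minets, Schiffmann and Vasserot \cite{MMSV} let a deformed $W_{1+\infty}$--algebra act on tautological classes in rational homology, and show that it acts faithfully on the universal tautological ring. Their algebra is not completed, whereas the rank $r$ relations are infinite sums. Hall algebras of quivers in oriented theories appear in \cite{YZ}. To our knowledge, Theorem \ref{thm:vanish} is new for general formal group laws, and Theorems \ref{thm:pbw} and \ref{thm:action}(b) are new already in $K$--theory.

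The correspondences we use, the shape of formula \eqref{eqn:def w}, and the telescoping argument for Theorem \ref{thm:vanish} are due to Negu\c{t} \cite{N2,N4}. Excision along the diagonal and testing against tautological classes are used in \cite{N3}. The main new step is to compute all Hecke operators on certain smooth versal families, stratified by the singularity of the sheaf. This is in the spirit of the theory of Thom polynomials \cite{Ri}, and we reach these families by Jouanolou's trick, as in \cite{GT}.

Some things are not done here. Outside $K$--theory we give no closed formula for $\{w_{n,k},w_{n',k'}\}$. We do not treat sheaves with torsion, nor the Borel--Moore variant of \eqref{eqn:homology}. The paper is organized as follows:

\begin{itemize}
\item In Section \ref{sec:hecke}, we define $\CH_r$ and construct the versal families.
\item In Section \ref{sec:currents}, we define the $w_{n,k}$ and prove Theorem \ref{thm:vanish}.
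\item In Section \ref{sec:algebra}, we prove Theorem \ref{thm:pbw}.
\item In Section \ref{sec:action}, we prove Theorem \ref{thm:action}.
\item In Section \ref{sec:k}, we specialize to $K$--theory and prove Corollary \ref{cor:k}.
\end{itemize}

\section{Hecke operators}\label{sec:hecke}

\subsection{}
All schemes are quasi-projective. We use the following facts from \cite{LM}. The theory $\Omega_*$ has projective push-forwards, refined l.c.i.\ pull-backs and Chern classes, with the usual compatibilities. It ignores nilpotents, is invariant under affine bundles, and has a projective bundle formula and a right exact localization sequence. It vanishes in negative degrees, and $\Omega_*\otimes_\BL\BZ=\Chow_*$. Finally, $\Omega_*(T)$ is generated over $\BL$ by push-forwards of fundamental classes of smooth schemes of dimension $\leq\dim T$.

Let $F_ih_*(T)$ be the $R$--submodule generated by $\Omega_{\leq i}(T)$. Thus $F_{-1}=0$, and $F_{\dim T}$ is everything.

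\subsection{}
A \textbf{family} over $T$ consists of a smooth morphism $\CS\to T$ of relative dimension 2, a section $x$, and a $T$--flat coherent sheaf $\CF$ on $\CS$ whose fibers are torsion free of rank $r$. We put $\tau_i=c_i(x^*T_{\CS/T})$ and $\omega=x^*\omega_{\CS/T}$. The \textbf{defect} of a fiber $\CF_t$ at a point is the length of $\CF_t^{\vee\vee}/\CF_t$ there.

A \textbf{step} of length $m$ is an inclusion $\CG'\subset\CG$ of two such sheaves, whose quotient $Q$ is killed by $\CI_x^m$ and flat of rank $m$ over the base. The steps down from $\CF$ are parametrized by the punctual Quot scheme $\Quot^m(\CF)$. By the duality $Q\mapsto\sExt^2(Q,\CO)$, the steps up from $\CF$ are parametrized by $\Quot^m(\sExt^1(\CF,\CO))$. Both schemes are projective over $T$. The image of the second is the locus $T_{\geq m}$ where the defect at $x$ is at least $m$. Hence this locus is closed, and it is empty for $m\gg0$.

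Iterating these two constructions finitely many times produces a \textbf{tower} $Y\to T$. It carries a \textbf{final sheaf}, which is identified with $\CF$ away from $x$. Its \textbf{degree} is the total length of the steps up minus that of the steps down. Two final sheaves \textbf{coincide} if their identification away from $x$ extends to an isomorphism. We also use families with two sections $x,y$, and then each step may take place at either section.

\begin{lemma}
Let $Y,Y'$ be towers. The points of $Y\times_TY'$ at which the final sheaves coincide form a closed subset $E(Y,Y')$. With its reduced structure, the final sheaves coincide as families over it.
\end{lemma}

\begin{proof}
Let $X\subset Y\times_TY'$ be an integral subscheme, and let $j$ be the inclusion of the complement of the sections in $\CS_X$. Both final sheaves lie in $j_*j^*\CF_X$. Over a dense open subset of $X$, their sum is flat with torsion free fibers, and its quotients by the two sheaves are flat. There, the sheaves coincide either as families or at no point. So $E(Y,Y')$ is constructible.

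It remains to show that if $X$ is reduced and the sheaves coincide over a dense open subset $X^\circ$, then they coincide over $X$. They are identified outside the part of the sections which lies over $X\setminus X^\circ$. Along that locus both have depth $\geq2$, because the depth of a flat module is the depth of the base plus the depth of the fiber. So both are direct images from the complement.
\end{proof}

\subsection{}
Define the group of \textbf{Hecke cycles} of a family by:
$$
Z(T)=\Coker\Big[\bigoplus_{Y,Y'}h_*(E(Y,Y'))\xrightarrow{\ \mathrm{pr}_{1*}-\mathrm{pr}_{2*}\ }\bigoplus_Yh_*(Y)\Big]
$$
Thus a class on a projective $T$--scheme which maps to a tower gives an element of $Z(T)$, and this element depends on the map only through the final sheaf. The group $Z(T)$ is graded by the degree of towers, and it has a push-forward $p:Z(T)\to h_*(T)$. Being a cokernel, it inherits projective push-forwards, refined pull-backs, invariance under affine bundles and the right exact localization sequence. It commutes with change of $R$. It is unchanged if $\CS$ is replaced by an \textbf{\'etale neighborhood}, meaning an \'etale map $\CS'\to\CS$ with a lift of the scheme-theoretic union of the sections.

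\begin{definition}\label{def:hecke}
A \textbf{Hecke operator} of degree $n$ assigns to each family an $R$--linear map from $h_*(T)$ to the degree $n$ part of $Z(T)$, compatibly with projective push-forwards, refined l.c.i.\ pull-backs and \'etale neighborhoods. These operators form the module $\CH_{r,n}$.
\end{definition}

A Hecke operator can be applied to the final sheaf of a tower. By the Lemma, it therefore acts on $Z(T)$, and this defines the product in $\CH_r$. With two sections, an operator $a$ acts in two ways, denoted by $a_x$ and $a_y$. Note that $a$ is determined by the classes $a[T]$ for smooth $T$.

\subsection{}\label{sub:models}
We now construct the versal families. Let $G$ be the variety of pairs of idempotent $m\times m$ matrices of ranks $2$ and $w\geq1$. It is affine, and it is an affine bundle over a product of two Grassmannians. Let $P=G\times\BA^M$, with $M\geq m$, and let $\CT,\CW$ be the images of the idempotents. Choose:
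\begin{itemize}
\item a vector bundle $E$ on $P$ with $E\oplus\CT\cong T_P$;
\item a finite-dimensional space $\Gamma\subset H^0(P,E)$ which generates $E$;
\item an integer $N$, and a finite-dimensional space $\Theta\subset\Hom(\CW,\CO^{w+r})$ which surjects onto the $N$--jets at every point of $P$.
\end{itemize}
Let $B'$ be the space of $(z,s)\in P\times\Gamma$ such that $s$ vanishes transversally at $z$. It is smooth of relative dimension 2 over $\Gamma$, with relative tangent class $[\CT]$. It is also open in a vector bundle over $P$, so its Chow ring is generated by the Chern classes of $\CT$ and $\CW$.

Let $B\subset B'\times\Theta$ be the open set of $(z,s,\phi)$ such that, on the surface $\{s=0\}$, the degeneracy locus of $\phi$ is finite near $z$ and $\Coker\phi$ has defect $\leq N$ at $z$. By base change, the morphism $B\to\Gamma\times\Theta$ and the sheaf $\Coker\phi$ give a family over $B$, and a family with two sections over $B_2=B\times_{\Gamma\times\Theta}B$. We call $B$ a \textbf{model}.

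A model \textbf{induces} a family over a smooth scheme $T$ if there are an affine bundle $T'\to T$ and a map $f:T'\to B$ (or $B_2$, for two sections) such that the two families over $T'$ have a common \'etale neighborhood. In this case pull-back along $f$ sends $a[B]$ to $a[T]\in Z(T)\cong Z(T')$, for every Hecke operator $a$.

\begin{proposition}\label{prop:model}
Any finite set of families over smooth schemes is induced by one model.
\end{proposition}

\begin{proof}
Taking disjoint unions, we may consider one family with two sections, possibly equal. By Jouanolou's trick we may assume that $T$ is affine, so the union $\xi$ of the sections is affine. Let $J\to\CS$ be a torsor under a vector bundle $V$, with $J$ affine. It has a section $\sigma$ over $\xi$. The function $j\mapsto j-\sigma$ is a section of $V$ over $J|_\xi$, and we extend it to $J$. Its zero locus is \'etale over $\CS$ along $\sigma(\xi)$. Passing to a principal open subset of this locus, we may assume that $\CS$ is affine.

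Choose a resolution $0\to\CW_0\to\CO^{w+r}\to\CF\to0$. Choose a map $\CS\to G$ which pulls back $\CT,\CW$ to $T_{\CS/T},\CW_0$, and a closed embedding $\CS\to\BA^M$. Then $\CS$ is closed in $P\times T$, and its normal bundle is stably isomorphic to $E$. After increasing $M$, the two are isomorphic. Lift the resulting isomorphism $E^\vee|_\CS\to\CI_\CS/\CI_\CS^2$ to a section $s$ of $E$ on $P\times T$. Then $\CS$ is open in the zero locus of $s$, and $s$ is fiberwise transversal along it. Extend $\CW_0\to\CO^{w+r}$ to a map $\phi$ on $P\times T$. For $N,\Gamma,\Theta$ large enough, $(s,\phi)$ is a map $T\to\Gamma\times\Theta$, and $\CS$ is open in the pull-back of $B$. The two sections give $f$.
\end{proof}

\section{The currents}\label{sec:currents}

\subsection{}
For a line bundle $L$, put $\langle L\rangle=-c_1(L^\vee)$. There is a series $\nu$ in two variables over $\BL$, with constant term 1, such that:
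$$
c_1(L^\vee\otimes L')=(\langle L'\rangle-\langle L\rangle)\cdot\nu(\langle L\rangle,\langle L'\rangle)
$$
Extend it to a bimultiplicative class $\nu(E,E')$ of virtual bundles. Similarly, extend $c(L,z)=z-\langle L\rangle$ multiplicatively. Rational functions of $z$ are expanded at infinity, and $\Res$ is the coefficient of $z^{-1}$.

Let $C=[W\to V]$ be a map of vector bundles on $T$, with class $V-W$. Let $\BP^-(C)$ be the scheme of line bundle quotients $V\to L$ which kill $W$, and $\BP^+(C)$ the scheme of line subbundles $L\subset W$ which map to 0 in $V$. Each is the zero locus of a section of a vector bundle on a projective bundle. Write $\pi^{\mathrm{vir}}$ for the pull-back to the projective bundle followed by the Gysin map of this section, and define:
\begin{equation}\label{eqn:pull}
\pi_-^!=\nu(C-L,L)\,\pi^{\mathrm{vir}},\qquad
\pi_+^!=(-1)^{\rk C+1}\,\nu(L,-C-L)\,\pi^{\mathrm{vir}}
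\end{equation}
Quillen's formula (see \cite{V}) writes the push-forward along a projective bundle as a sum over Chern roots, with the Euler class of the relative tangent bundle as denominator. The factors $\nu$ turn all formal differences into ordinary ones. So, with $\ell=\langle L\rangle$, we have:
\begin{equation}\label{eqn:push}
\pi_*\big(f(\ell)\,\pi_-^!\alpha\big)=\Res\frac{f(z)}{c(C,z)}\,\alpha,\qquad
\pi_*\big(f(\ell)\,\pi_+^!\alpha\big)=\Res f(z)c(C,z)\,\alpha
\end{equation}
for every formal group law.

\subsection{}
Consider a family, and a sheaf $\CG$ which is reached from $\CF$ by a tower of degree $n$. Choose a locally free resolution $\CW\to\CV$ of $\CG$, and put:
$$
C(\CG)=[W\to V]=x^*[\CW\to\CV]\otimes\omega^n,\qquad c(C(\CF),z)=\sum_{i\geq0}\gamma_iz^{r-i}
$$
To a step $\CG'\subset\CG$ of length one, with quotient $x_*\CL$, attach the line bundle $L=\CL\otimes\omega^n$. It is a quotient of the term $V$ of $C(\CG)$. Since $\mathrm{Tor}_2(x_*\CL,\CO_x)=\CL\otimes\omega$, it is also a subbundle of the term $W$ of $C(\CG')$. In this way $\BP^-(C(\CG))$ parametrizes the steps down from $\CG$, and $\BP^+(C(\CG'))$ parametrizes the steps up from $\CG'$ (see \cite[Section 4]{N4}).

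A \textbf{descent} of length $d$ is a composition of $d$ pull-backs $\pi_-^!$ along steps down. The first uses the complex $C$ of the current sheaf. Each later one uses $[W/L\to V]$ instead, where $L$ comes from the preceding step. An \textbf{ascent} is defined in the same way with $\pi^!_+$, the later steps using $[W\to\Ker(V\to L)]$. Apart from the factors in \eqref{eqn:pull}, these are the pull-backs to the dg schemes $\mathfrak{Z}_d^\bullet$ of \cite{N4}. They do not depend on the resolutions: after passing to an affine bundle, two choices of $C$ differ by summands $[K\xrightarrow{\sim}K]$, which do not affect \eqref{eqn:pull}.

For $\alpha\in h_*(T)$, let $\alpha_{d_1,d_2}$ be the result of an ascent of length $d_2$ followed by a descent of length $d_1$. Let $\widetilde\CF$ be the sheaf at the top, and let $\ell_2$ and $\ell_1$ be the classes $\ell$ of the steps just before and just after it. Define $w_{n,k}$ by:
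\begin{equation}\label{eqn:def w}
w_n(z)\,\alpha=\sum_{k\geq0}z^{r-k}\,w_{n,k}\,\alpha=\sum_{d_2-d_1=n}\frac{c(C(\widetilde\CF),z)}{(\ell_1-z)(z-\ell_2)}\ \alpha_{d_1,d_2}
\end{equation}
Here $d_1,d_2\geq 0$, and the factor containing $\ell_i$ is omitted if $d_i=0$. In particular, $w_{n,0}=\delta_n^0$. The sum is finite on any family because the defect is bounded, so $w_{n,k}\in\CH_{r,n}$. This operator is defined over $\BL$ and lowers dimension by $rn+k$. In a product of operators, each factor counts the powers of $\omega$ from its own input.

\subsection{}
The following is a cobordism version of \cite[Lemma 6.2]{N4}; compare also the projectivization formula of \cite{J}. Let $C=[W\to V]$, and let $V\to L_2$ be a line bundle quotient which kills $W$. It defines a section $\delta:T\to\BP^-(C)$. Put $C'=[W\to\Ker(V\to L_2)]$, and let $\widetilde L$ be the tautological bundle on $\BP^+(C')$. On the latter scheme, put $C''=[W/\widetilde L\to V]$. Let $\varepsilon:\BP^-(C'')\to\BP^-(C)$ forget $\widetilde L$, and let $L_1$ be the tautological bundle on $\BP^-(C)$.

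\begin{lemma}\label{lem:key}
For $m\geq0$ and $\alpha\in h_*(T)$, we have in $h_*(\BP^-(C))$:
$$
\Res\frac{z^mc(C,z)}{(\ell_1-z)(z-\ell_2)}\ \pi_-^!\alpha=\varepsilon_*\pi_-^!\big(\tilde\ell^m\,\pi_+^!\alpha\big)-\delta_*(\ell_2^m\alpha)
$$
If no $L_2$ is given, the same holds with $C'=C$, omitting $z-\ell_2$ and the last term.
\end{lemma}

\begin{proof}
We may take $h=\Omega$, $T$ smooth and $\alpha=[T]$. After passing to a flag bundle and an affine bundle, $T$ is affine, $W=\bigoplus W_j$ and $V=\bigoplus_{i\geq0}V_i$ are sums of line bundles, and $V\to L_2$ is the projection to $V_0$. For any large $N$, these line bundles are pulled back from a product $X$ of copies of $\BP^N$. So the data are pulled back from the total space $U\to X$ of $\Hom(W,\bigoplus_{i>0}V_i)$. We work over $U$, and write $v_i=\langle V_i\rangle$, $w_j=\langle W_j\rangle$.

Stratify $\BP^-(C)$ by the largest $i$ such that $V_i\to L_1$ is non-zero. Each stratum is an iterated affine bundle over $X$. Hence $\Omega_*(\BP^-(C))$ is generated over $\Omega^*(X)$ by extensions $\zeta_i$ of the fundamental classes of the strata to their closures. Let $\rho_i$ be the push-forward to $U\times_X\BP(V)$, followed by the restriction to the section $(0,V\to V_i)$. The matrix $\rho_i(\zeta_{i'})$ is triangular. Its diagonal entries are Euler classes of normal bundles, so up to units they are products of differences $v_i-v_{i'}$ ($i'\neq i$) and $v_i-w_j$. Suppose that a class $\sum a_i\zeta_i$ is killed by all $\rho_i$. Then the $a_i$ are killed by the determinant, so they vanish to order $N-\mathrm{const}$ in the $v_i,w_j$. For large $N$, such a class pulls back to 0 over $T$.

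It is therefore enough to apply each $\rho_i$ to the desired identity. Put:
$$
g_i=\frac{z^mc(C,z)}{(v_i-z)(z-v_0)}\cdot\nu(V-V_i,V_i)\prod_j(v_i-w_j)
$$
The left-hand side gives the sum of the residues of $g_i$ at all finite poles. By \eqref{eqn:push}, the term with $\varepsilon$ gives the sum of the residues at the $w_j$. There is another pole only if $i=0$. It lies at $v_0$, with residue:
$$
-v_0^m\,\nu(V-V_0,V_0)\prod_{i>0}(v_0-v_i)=-\rho_0(\delta_*\ell_2^m)
$$
This proves the first statement. For the second, use $U=\Hom(W,V)$ and omit $z-v_0$; the only poles are then the $w_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanish}]
We must show that $\Res z^mw_n(z)\alpha=0$ for all $m\geq0$. For $d_1,d_2\geq1$, define $X_{d_1,d_2}\in Z(T)$ as follows. Perform an ascent of length $d_2$, multiply by $\ell_2^m$, undo the last step, and continue with $d_1-1$ steps down as the later steps of a descent. Put $X_{d_1,d_2}=0$ if $d_1d_2=0$. We claim that the $(d_1,d_2)$ summand of \eqref{eqn:def w} contributes:
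$$
X_{d_1+1,d_2+1}-X_{d_1,d_2}
$$
If $d_1=0$, this is the second formula in \eqref{eqn:push}. If $d_1>0$, apply Lemma \ref{lem:key} to $C(\widetilde\CF)$. The remaining $d_1-1$ steps down commute with $\varepsilon_*$ and $\delta_*$, and these maps preserve the final sheaf, which proves the claim. The sum over $d_2-d_1=n$ is finite and telescopes to 0.
\end{proof}

\section{The algebra $\CH_r$}\label{sec:algebra}

\subsection{}
We first compute leading terms. Let $D_{d,k}$ (respectively $D'_{d,k}$) be the descent of length $d$, multiplied by $\ell^{k-1}$ for its first (respectively last) step. Let $A_{d,k}$ be the ascent of length $d$, multiplied by $\ell^{k-1}$ for its last step.

On a tower, let $\CQ$ be the virtual bundle obtained by adding the quotients of the steps down and subtracting those of the steps up. If $\CS\to T$ is projective, then $\CQ=R\Gamma(\CF)-R\Gamma(\CG)$ depends only on the final sheaf $\CG$, so its characteristic classes act on $Z(T)$. Let $b(\CQ)$ be the multiplicative class with $b(L)=1+\sum_{i\geq 1} b_i\langle L\rangle^i$, where the $b_i$ are new scalars.

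Let $a$ be a product of the operators defined so far. A step of length one changes the class of the derived restriction to $x$ by $\CL\otimes\wedge^\bullet x^*\Omega^1_{\CS/T}$. Therefore:
\begin{equation}\label{eqn:constant}
c(C(\CG),z)\equiv c(C(\CF),z)\mod\fm
\end{equation}
for every intermediate sheaf $\CG$. Iterating \eqref{eqn:push} shows that $p(b(\CQ)\,a\alpha)$ is a universal series in the $\tau_i,\gamma_i$ applied to $\alpha$. Let $\sigma(a)$ be its constant term. It is computed by putting $c(C(\CG),z)=z^r$ throughout, so $\sigma(aa')=\sigma(a)\sigma(a')$, and:
\begin{equation}\label{eqn:symbol}
p(b(\CQ)\,a\alpha)\equiv\sigma(a)\,\alpha\mod F_{i-1}\qquad\text{for }\alpha\in F_i
\end{equation}

\begin{lemma}\label{lem:leading}
Let $1\leq k\leq r$.

(a) Each of $\sigma(D_{d,k})$, $\sigma(D'_{d,k})$, $-\sigma(w_{-d,k})$ is a homogeneous integer polynomial equal to $b_{rd-k}$ plus decomposable terms. For $(d,k)=(1,r)$ it is equal to $1$.

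(b) In Chow groups, for $n\geq0$, we have $p(w_{n,k}\alpha)\equiv P_{n,k}\alpha$ modulo $\fm$. Here $P_{n,k}$ is a homogeneous integer polynomial in the $\gamma_i$, equal to $\gamma_{rn+k}$ plus decomposable terms.
\end{lemma}

\begin{proof}
(a) Ascents lower dimension, so only $d_2=0$ contributes to $\sigma(w_{-d,k})$, which is thus $-\sigma(D_{d,k})$. By \eqref{eqn:push}, we must compute the coefficient of $(z_1\cdots z_d)^{-1}$ in:
$$
\frac{z_e^{k-1}\prod_{i=1}^d z_i^{-r}(1+b_1z_i+\cdots)}{\prod_{i=2}^d(z_i-z_{i-1})},\qquad\text{where}\quad\frac1{z_i-z_{i-1}}=\sum_{a_i\geq0}\frac{z_{i-1}^{a_i}}{z_i^{a_i+1}}
$$
and $e$ is $1$ or $d$. With $a_1=-1$, $a_{d+1}=0$ and $b_0=1$, it is the sum of $b_{j_1}\cdots b_{j_d}$ over $a_2,\dots,a_d\geq0$, where $j_i=r+a_i-a_{i+1}-(k-1)\delta_i^e$. The case $d=1$ is clear. If $d>1$ then $j_d>0$, so a linear term must have $j_1=\dots=j_{d-1}=0$. These equations have exactly one non-negative solution.

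(b) Write $c(z)=c(C(\CF),z)$. Put $U_0=1$, and let $U_d(z)=\sum_{k\geq1} U_{d,k}z^{-k}$, where $U_{d,k}$ is the coefficient of $(z_1\cdots z_d)^{-1}$ in $z_d^{k-1}\prod c(z_i)/\prod(z_i-z_{i-1})$. Push \eqref{eqn:def w} forward using \eqref{eqn:push} and \eqref{eqn:constant}. The term $d_1=0$ gives $c(z)U_n(z)$. The term $d_1=1$ gives $-U_{n+1}(z)$, which has only negative powers of $z$. The terms with $d_1>1$ vanish, since their last step uses a complex of rank $r+1\geq2$ and no power of $\ell$.

So $P_{0,k}=\gamma_k$, and for $n>0$ the polynomial $P_{n,k}$ has the same linear term as $U_{n,k}$. Expanding as in (a), $U_{n,k}$ is the sum of $\gamma_{j_1}\cdots\gamma_{j_n}$ with $j_i=r-a_i+a_{i+1}+(k-1)\delta_i^n$. Now $j_1>0$, and $j_2=\dots=j_n=0$ has exactly one solution.
\end{proof}

Thus the polynomials of each kind in (a), other than $1$, freely generate $\BZ[b_1,b_2,\dots]$. In particular, their products with a fixed value of $\sum d_i$ are part of a basis. The $P_{n,k}$ freely generate $\BZ[\gamma_1,\gamma_2,\dots]$.

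\begin{lemma}\label{lem:bad}
Let $\CO(1)$ be very ample on a smooth projective surface, and let $\rho\geq1$. The maps $\CO(-j)^w\to\CO^{w+\rho}$ with infinite degeneracy locus form a closed subset of codimension $>j$.
\end{lemma}

\begin{proof}
Closedness is semicontinuity of fiber dimension. The bundle $\CO(j)$ separates $j+1$ points, so degeneracy at $j+1$ given points imposes $(j+1)(\rho+1)$ conditions. The points depend on $2(j+1)$ parameters. For a map which degenerates along a curve, they can be chosen in a family of dimension $j+1$. So the codimension is at least $(j+1)\rho$.
\end{proof}

\subsection{}
Write a product $\tau_1^{i}\tau_2^{i'}w_\mu$ as $w_-\kappa$, where $w_-$ collects the factors $w_{n,k}$ with $n<0$. Its \textbf{order} $|\kappa|$ is the amount by which $\kappa$ lowers dimension. In each degree there are finitely many such products of given order. Those of order $>\dim T$ vanish on $h_*(T)$. Hence every series as in Theorem \ref{thm:pbw} defines a Hecke operator.

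\begin{proposition}\label{prop:independent}
For each $j$ there is a family over a smooth scheme $T_j$ with the following property. If a series $\sum a_{w_-,\kappa}\,w_-\kappa$ of fixed degree, with $a_{w_-,\kappa}\in R$, kills $[T_j]$, then all its coefficients of order $\leq j$ vanish.
\end{proposition}

\begin{proof}
Let $\CT,\CW$ be the tautological bundles on $\mathrm{Gr}(2,m)\times\mathrm{Gr}(w,m)$, with $m\gg w\gg j$. Consider the bundle of projective planes of lines in $\CT\oplus\CO$, with the section $x=\CO$. The fiberwise maps $\phi:\CW(-j)\to\CO^{w+r}$ form a vector bundle. Let $T_j$ be the open subset where $\phi$ has finite degeneracy locus, and let $\CF=\Coker\phi$. By Lemma \ref{lem:bad}, the associated graded of $h_*(T_j)$ agrees with $R[\tau_1,\tau_2,\gamma_1,\gamma_2,\dots]$ in codimension $\leq j$.

Let $i\leq j$ be the smallest order of a non-zero coefficient. Apply $p\circ b(\CQ)$ to the relation. By \eqref{eqn:symbol}, the part of codimension $i$ reads:
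$$
\sum_{|\kappa|=i}a_{w_-,\kappa}\,\sigma(w_-)\,p(\kappa[T_j])=0
$$
where $p(\kappa[T_j])$ is computed in Chow groups. By \eqref{eqn:constant} and Lemma \ref{lem:leading}(b), this class is the corresponding monomial in $\tau_1,\tau_2$ and the $P_{n,k}$, up to terms in a higher power of $\fm$. So these classes form a basis in codimension $i$. For fixed $\kappa$, the degree of $w_-$ is fixed, so the $\sigma(w_-)$ are part of a basis too. All coefficients of order $i$ thus vanish, a contradiction.
\end{proof}

\subsection{}
We turn to spanning, and treat steps down, steps up and commutators in turn.

\begin{proposition}\label{prop:down}
Suppose that $\CF$ is locally free near $x$. Then $\Chow_*(\Quot^m(\CF))$ is spanned by the push-forwards of the classes $D_{d_1,k_1}\cdots D_{d_s,k_s}\alpha$, with $\sum d_i=m$ and $\alpha\in\Chow_*(T)$. The same holds for $D'$.
\end{proposition}

\begin{proof}
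By Noetherian induction and localization we may shrink $T$. So we may assume that the family is $T\times(\BA^2,0,\CO^r)$, up to \'etale neighborhoods. Then the Quot scheme is $T\times Q$, where $Q$ is the punctual Quot scheme of the plane. The latter is paved by affine spaces indexed by the $r$--tuples of partitions of total size $m$ (see \cite[Section 3]{NY}). Let $p_r(m)$ be their number. Then $\Chow_*(T)\otimes\Chow_*(Q)$ surjects onto $\Chow_*(T\times Q)$, so we may take $T$ to be a point.

There are $p_r(m)$ ordered products with $\sum d_i=m$ and $1\leq k_i\leq r$. By Lemma \ref{lem:leading}(a), integration against $b(\CQ)$ sends their classes to part of a basis of $\BZ[b_1,b_2,\dots]$. So they span a free direct summand of rank $p_r(m)$ in $\Chow_*(Q)$. This group has $p_r(m)$ generators, so they span all of it.
\end{proof}

\begin{proposition}\label{prop:up}
Let $B$ be a model, let $n\leq N$, and let $Y_n\to B$ be the scheme of steps up of length $n$. Then $\Chow_*(Y_n)/\fm$ is spanned by the push-forwards of the classes $A_{d_1,k_1}\cdots A_{d_s,k_s}\,g\,[B]$, where $\sum d_i=n$ and $g$ is a polynomial in the $\gamma_i$.
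\end{proposition}

\begin{proof}
We have $\sExt^1(\CF,\CO)=\Coker\phi^\vee$. Consider $Y'=\Quot^n(\CW^\vee)$ over $B'$, with its universal quotient $Q$. Composition with $\phi^\vee$ gives a map of vector bundles $\Theta\otimes\CO\to Q^{w+r}$ on $Y'$. It is surjective by the condition on jets, and $Y_n$ is open in its kernel. So the pull-back $\Chow_*(Y')\to\Chow_*(Y_n)$ is onto. It is the pull-back to $Y'\times_{B'}B$, followed by the Gysin map of a section of $Q^{w+r}$.

Apply Proposition \ref{prop:down} in rank $w$. It shows that $\Chow_*(Y')$ is spanned by products of the $D'_{d,k}$, applied to polynomials in the Chern classes of $\CT$ and $\CW$. On $B$, these are polynomials in the $\tau_i,\gamma_i$. Such a class lives on the scheme of flags $\CW^\vee=\CK_0\supset\dots\supset\CK_n$, with line bundle quotients $M_1,\dots,M_n$. There our Gysin map is the composition of those of the bundles $M_i^{w+r}$. Refined pull-backs commute, so we may apply the $i$-th of them right after the $i$-th step.

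At that stage $\phi^\vee$ factors through $\CK_i$. The derived duals $\CF_i$ of the complexes $[\CO^{w+r}\to\CK_i]$ form a chain of steps $\CF=\CF_0\subset\CF_1\subset\cdots$, with quotients $\CL_i=(M_i\otimes\omega)^\vee$. Choose a resolution $\CE_1\to\CE_0$ of $\CK_i$ such that $\phi^\vee$ lifts to $\CE_0$. Then $\CF_i$ is resolved by:
$$
\CE_0^\vee\longrightarrow\CE_1^\vee\oplus\CO^{w+r}
$$
The surjection onto $\CL_i$ is zero on the second summand, and dual to $M_i\otimes\omega\subset x^*\CE_1$ on the first. Hence the step down from $\CK_i$ followed by the next Gysin map is defined by the same section on $\BP(x^*\CE_0)$ as the step up from $\CF_i$. This holds both for the first step of a descent or ascent and for the later ones. Modulo $\fm$, the two classes $\ell$ differ by a sign. So each $D'_{d,k}$ turns into $\pm A_{d,k}$.
\end{proof}

\begin{proposition}\label{prop:commutator}
Let $a,a'$ be series in the ordered monomials, and let $B$ be a model with diagonal $\Delta:B\to B_2$. There is a class $\beta\in Z(B)$ such that:
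\begin{equation}\label{eqn:beta}
[a_x,a'_y]\,[B_2]=\Delta_*\beta,\qquad [a,a']\,[B]=\tau_2\beta
\end{equation}
Consequently, $a$ and $a'$ commute on $Z(T)/\tau_2$ for every family.
\end{proposition}

\begin{proof}
Where the sections are disjoint, steps at one of them do not change the complexes at the other. The two compositions then live on the same fiber product of towers and have the same final sheaf. They are equal, because refined pull-backs and Chern classes commute. The localization sequence gives $\beta$. Pulling back along $\Delta$, whose normal bundle has top Chern class $\tau_2$, gives the second formula. By Proposition \ref{prop:model}, $[a,a'][T]\in\tau_2Z(T)$ for all smooth $T$, and the last claim follows by push-forward.
\end{proof}

\begin{proposition}\label{prop:span}
For any model $B$, the $\BK$--module $Z(B)$ is spanned by the classes $w_\mu[B]$.
\end{proposition}

\begin{proof}
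It suffices to treat $h=\Omega$. Then $Z(B)$ is non-negatively graded by dimension, so by the graded Nakayama lemma we may pass to Chow groups. The ideal $\fm$ acts nilpotently, so we may also work modulo $\fm$.

We first show that $Z(B)/\fm$ is generated from $[B]$ by the operators $D_{d,k},\gamma_k,A_{d,k}$, for all $d,k\geq1$. Let $\Sigma_n=B_{\geq n}\setminus B_{\geq n+1}$, with its reduced structure. Over $\Sigma_n$, the sheaf $\sExt^1(\CF,\CO)/\CI_x^n$ has constant rank $n$, so it is flat. Thus $\Sigma_n$ is the reduced scheme of an open subset of $Y_n$, and it carries a step $\CF\subset\CE$ with $\CE$ locally free near $x$. The final sheaf of any tower over $\Sigma_n$ maps to $\CE$ by Hartogs' theorem. The map is injective on fibers, so it has flat cokernel. Therefore $Z(\Sigma_n)$ is spanned by the groups $\Chow_*(\Quot^m(\CE))$.

By Propositions \ref{prop:down} and \ref{prop:up}, $Z(\Sigma_n)/\fm$ is then spanned by the restrictions of the classes $D\cdots D\,A\cdots A\,g[B]$, where the ascents have total length $n$. These classes live on towers which lie over $B_{\geq n}$. The localization sequence and descending induction on $n$ prove our claim.

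Next, put $g_{-d,k}=-D_{d,k}$, $g_{0,k}=\gamma_k$ and $g_{d,k}=A_{d,k}$. Modulo $\fm$, formula \eqref{eqn:def w} says that $w_{n,k}-g_{n,k}$ is a sum of products of operators $g_{n',k'}$ with $k'<k$. This sum is finite on any given class. By induction on $k$, a subgroup of $Z(B)/\fm$ which is preserved by all $w_{n,k}$ is preserved by all $g_{n,k}$. Hence $Z(B)/\fm$ is generated from $[B]$ by the $w_{n,k}$. These vanish for $k>r$ by Theorem \ref{thm:vanish}, and they commute by Proposition \ref{prop:commutator}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pbw}]
Uniqueness follows from Proposition \ref{prop:independent}. Let $a\in\CH_{r,n}$. For every model $B$, Proposition \ref{prop:span} gives a combination $a^B$ of ordered monomials of degree $n$ such that $a[B]=a^B[B]$. Then $a[T]=a^B[T]$ whenever $B$ induces $T$. If $B$ induces $T_j$, the coefficients of $a^B$ of order $\leq j$ are determined by $a[T_j]$. Since one model induces any two of the $T_j$, these coefficients define a series $a^\infty$. Given a family over a smooth scheme $T$, choose a model which induces both $T$ and $T_{\dim T}$. Then $a[T]=a^B[T]=a^\infty[T]$. So $a=a^\infty$.

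Now let $a,a'$ be homogeneous, and write the class in \eqref{eqn:beta} as $\beta=e^B[B]$, with $e^B$ a combination of ordered monomials. If $B$ induces $T_j$, then:
\begin{equation}\label{eqn:approx}
[a,a']=\tau_2e^B\quad\text{up to terms of order}>j
\end{equation}
As $j$ is arbitrary, all coefficients of $[a,a']$ are divisible by $\tau_2$. The quotient is unique, because $\tau_2$ is not a zero divisor in $\BK$.
\end{proof}

\section{The $\CH_r$--action}\label{sec:action}

\subsection{}
A map from a projective scheme $T$ to $\CM\times S$ defines a family, with $\CS=T\times S$. Steps preserve slope stability and semistability, so final sheaves define a homomorphism $Z(T)\to h_{\CM\times S}$. Hence $\CH_r$ acts on $h_{\CM\times S}$ by endomorphisms. Let $\Phi(a)$ be the pull-back $h_\CM\to h_{\CM\times S}$ followed by $a$.

The same applies to a fine moduli space with compatible universal sheaves. Indeed, by Theorem \ref{thm:pbw} only steps of length one are needed, and compatibility says that their final sheaves are pulled back from the universal sheaf.

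\begin{proof}[Proof of Theorem \ref{thm:action}(a)]
The formula for $\Phi(aa')$ holds because Hecke operators commute with the refined pull-back along $\Delta$. For the commutator, it suffices to test on $[X]$, where $X$ is smooth, projective and maps to $\CM$. Choose a model which induces both $T_{\dim X+4}$ and the family with two sections over $X\times S\times S$. The preimage of the diagonal $B\subset B_2$ is an affine bundle over $X\times S$, so it is smooth of codimension 2. Pulling back \eqref{eqn:beta} therefore gives:
$$
[a_x,a'_y]\,[X\times S\times S]=\Delta_*\big(e^B[X\times S]\big)
$$
By \eqref{eqn:approx}, $e^B$ and $\{a,a'\}$ agree in order $\leq\dim X+2$. So they agree on $[X\times S]$.
\end{proof}

\subsection{}
Faithfulness requires a supply of complete families of stable sheaves on the given surface. Such a family $\CF$, over a smooth projective variety $X$ of dimension $j$, defines a functional $\int_X$ on the degree $j$ part of $\BZ[\gamma_1,\gamma_2,\dots]$. It is given by the Chern numbers of the derived restriction $\CF_o$ to $X\times\{o\}$, and does not depend on the point $o\in S$.

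\begin{lemma}\label{lem:enough}
The functionals $\int_X$ coming from families of slope stable sheaves with invariants $(r,c_1)$ generate the full dual lattice.
\end{lemma}

\begin{proof}
Let $X$ be a Schubert variety of dimension $j$ in a large Grassmannian, with tautological subbundle $\CW$ of rank $w$. The class $\xi=\CO^{w+1}-\CW$ has rank one, and its determinant $N$ is globally generated. As $X$ varies, the Chern numbers of $\xi$ generate the dual lattice. The operation $\xi\mapsto\xi\otimes(\det\xi)^{-2}$ is an involution on classes of rank one, so the same holds for $\xi N^{-2}$. It is thus enough to find a family with $[\CF_o]=r-1+\xi N^{-2}$ over a smooth birational modification of $X$.

By Lemma \ref{lem:bad} and the global generation of $\CW^\vee$, a general map $\CW\boxtimes\CO(-j)\to\CO^{w+1}$ has finite degeneracy locus over every point of $X$. By the Hilbert--Burch theorem, its cokernel is $\CI_Y\otimes(N\boxtimes\CO(wj))$, where $Y\subset X\times S$ is finite and flat over $X$. So $[(\CI_Y)_o]=\xi N^{-1}$. If $r=1$, we finish by twisting $\CI_Y$ by $N^{-1}$ and by a line bundle of class $c_1$.

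Let $r\geq2$. There is a slope stable vector bundle $\CE$ with invariants $(r,c_1)$ (\cite[Chapter 5]{HL}). Choose an exact sequence $0\to\CE'\to\CE\to\CJ_0\to0$, with $\CJ_0$ torsion free of rank one. By the Mehta--Ramanathan theorem (\cite[Chapter 7]{HL}), there are distinct smooth curves $C_0,\dots,C_j$ in a multiple of $H$, avoiding the singularities of $\CJ_0$, on which $\CE$ is stable. Let $C$ be their union. Imposing vanishing at enough general points, we get $\CJ\subset\CJ_0$ with $\Hom(\CE'(-C),\CJ\otimes\omega_S)=0$. By Serre duality, the first of the following maps is onto, and the second is onto as well:
$$
\Ext^1(\CJ,\CE')\longrightarrow H^1(C,\CE'\otimes\CJ^\vee)\longrightarrow\bigoplus_{i=0}^jH^1(C_i,\CE'\otimes\CJ^\vee)
$$
In each summand, the extensions which are not stable form a proper closed cone. So the extensions which are stable on none of the $C_i$ form a cone of codimension $\geq j+1$, and some subspace of dimension $j+1$ meets it only at 0. As $N$ is generated by $j+1$ sections, this subspace gives an extension:
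$$
0\longrightarrow\CO\boxtimes\CE'\longrightarrow\CF'\longrightarrow N^{-1}\boxtimes\CJ\longrightarrow0
$$
on $X\times S$. Every fiber is stable on some $C_i$, hence slope stable.

The quotient $(N^{-1}\boxtimes\CJ)\otimes\CO_Y$ of $\CF'$ is flat over a dense open subset of $X$. The relative Quot scheme is proper, so from this subset it extends to a finite flat quotient over a smooth birational modification $X'\to X$. Let $\CF$ be the kernel. Over the locus in $S$ where $\CJ$ is locally free, the original quotient was already flat, so it is unchanged there. For $o$ in this locus we get $[\CF_o]=r-1+\xi N^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:action}(b)]
Suppose that a non-zero series $a=\sum a_{w_-,\kappa}\,w_-\kappa$ acts by 0. Here the coefficients lie in $h_*(S)$, and $\kappa$ is a monomial in the $w_{n,k}$ with $n\geq0$. Let $i$ be minimal such that all coefficients lie in $F_i$. Let $j$ be the smallest order of a coefficient outside $F_{i-1}$.

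Take a family over $X$ of dimension $j$ as in Lemma \ref{lem:enough}. Apply $\Phi(a)$ to $b(R\Gamma\CF)[X]$, multiply by $b(R\Gamma\CG)^{-1}$, where $\CG$ is the universal sheaf of the target, and push forward to $S$. We find that $b(\CQ)\,a[X\times S]$ pushes forward to 0 on $S$. Reduce this identity modulo $F_{i-1}$. The terms with $|\kappa|<j$ disappear by the choice of $j$. Those with $|\kappa|>j$ disappear because $F_i\cdot F_1\subset F_{i-1}$. By \eqref{eqn:symbol} and Lemma \ref{lem:leading}, we are left with:
$$
\sum_{|\kappa|=j}a_{w_-,\kappa}\,\sigma(w_-)\int_XP_\kappa=0\quad\text{in }(F_i/F_{i-1})[b_1,b_2,\dots]
$$
where $P_\kappa$ is the monomial in the $P_{n,k}$ corresponding to $\kappa$. The $P_\kappa$ form a basis, so Lemma \ref{lem:enough} lets us isolate each $\kappa$. For fixed $\kappa$, the $\sigma(w_-)$ are part of a basis. Thus all coefficients of order $j$ lie in $F_{i-1}$, a contradiction.
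\end{proof}

\section{The deformed $W$--algebra}\label{sec:k}

\subsection{}
Let $R=\BZ$ with the multiplicative law, so that $h_*$ is the Grothendieck group of coherent sheaves (\cite{LM,Dai}) and $c_1(L)=1-L^{-1}$. If $q_1,q_2$ are the Chern roots of the cotangent plane, then $\omega=q=q_1q_2$ and $\tau_2=(1-q_1)(1-q_2)$. Moreover:
\begin{equation}\label{eqn:k pull}
\langle L\rangle=L-1,\qquad\pi_-^!=L^{1-\rk C}\,\pi^{\mathrm{vir}},\qquad\pi_+^!=(-1)^{\rk C+1}L\det C\cdot\pi^{\mathrm{vir}}
\end{equation}
In \cite[Section 5]{N4}, each generator of $\CA$ is assigned a descent or an ascent weighted by line bundles, or multiplication by a tautological class. These are Hecke operators. On the equivariant $K$--theory of the moduli spaces of framed sheaves on the plane, they satisfy the relations of $\CA$, and the resulting module is absolutely irreducible after localization (\cite{N1,N2}; see also \cite[Sections 1 and 5]{N4}).

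Let $V_m$ be the equivariant $K$--theory of the framed moduli space with $c_2=m$, completed at the augmentation ideal. It is free of rank $p_r(m)$ over the completed representation ring of the torus. Applying Hecke operators at the origin, on the finite-dimensional approximations of the Borel construction, makes $V=\bigoplus V_m$ an $\CH_r$--module.

\begin{proposition}\label{prop:plane}
The $\CH_r$--module $V$ is faithful.
\end{proposition}

\begin{proof}
Extend scalars to the fraction field. Write an operator of fixed degree as $\sum w_-\,a_{w_-,w_+}\,w_+$, where $w_\pm$ are ordered monomials in the $w_{n,k}$ with $\pm n>0$, and $a_{w_-,w_+}$ is a power series in $\tau_1,\tau_2,w_{0,1},\dots,w_{0,r}$. On the line $V_0$, the $w_{0,k}$ act as the classes $\gamma_k$ of the framing. So a non-zero series acts there by a non-zero scalar.

By irreducibility and Theorem \ref{thm:pbw}, the monomials $w_-$ of degree $-m$ applied to $V_0$ span $V_m$, and the monomials $w_+$ of degree $m$ span $\Hom(V_m,V_0)$. There are $p_r(m)$ of each kind, so both form bases. For a non-zero operator, let $m$ be the smallest degree of a monomial $w_+$ which occurs in it. Only these monomials contribute on $V_m$, so the operator is non-zero there.
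\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:k}]
Multiply each of the operators of \cite{N4} by $(\det\CQ)^{-r}$. On $V$ and on $K_\CM$, this amounts to conjugation by the line bundle $(\det R\Gamma\CF)^r$. So the new operators also satisfy the relations of $\CA$ on $V$. By Proposition \ref{prop:plane}, they define a homomorphism $\theta:\CA\to\CH_r$. Composing with $\Phi$ and conjugating back gives the action of Conjecture 1.1 of \cite{N4}.

The infinite sums which define the $W_{n,k}$ and their relations are finite on any family, so $\theta$ extends to them. By \cite[Section 6]{N4}, the operator $(-1)^kW_{n,k}$ is the sum over $d_2-d_1=n$ of the ascents and descents formed with $\pi^{\mathrm{vir}}$, weighted by the coefficient of $y^{-k}$ in:
$$
\frac{(-1)^{rd_2}q^{(k-r)d_2}(\det\CF_x)^{d_2}}{(\det\CQ_2)^r}\cdot\frac{\wedge^\bullet(\widetilde\CF_x/y)}{(1-y/\CL_1)(1-y/\CL_2)}
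$$
Here $\CQ_2$ and $\CQ_1$ are the quotients of the ascent and the descent, so $\CQ=\CQ_1-\CQ_2$. On the other hand, the factors in \eqref{eqn:k pull}, multiplied along a non-empty ascent and descent, give respectively:
$$
-(-1)^{rd_2}q^{r\binom{d_2}2}(\det\CF_x)^{d_2}L_2\qquad\text{and}\qquad q^{r\binom{n+1}2-r\binom{d_2+1}2}(\det\CQ_1)^{-r}L_1
$$
Insert these into \eqref{eqn:def w}, with $y=1+z$. The twist by $\omega^{d_2}$ at the top multiplies the coefficient of $y^{r-k}$ by $q^{kd_2}$, and we obtain:
\begin{equation}\label{eqn:compare}
\sum_{k\geq0}w_{n,k}\,z^{r-k}=q^{r\binom{n+1}2}\sum_{k\geq0}(-1)^k\,\theta(W_{n,k})\,(1+z)^{r-k}
\end{equation}
By Theorem \ref{thm:vanish}, $\theta(W_{n,k})=0$ for $k>r$. This completes (a), and gives a map $\CA_r\to\CH_r$. Its image contains $\tau_1,\tau_2$ and all $w_{n,k}$, so Theorem \ref{thm:pbw} gives (b).

For (c), discard the products with some $k_i>r$, which act by 0. Suppose that the remaining coefficients lie in $F_iK_S$, but not all in $F_{i-1}K_S$. Use \eqref{eqn:compare} to rewrite the sum as a series in the $w_\mu$, and reduce the coefficients modulo $F_{i-1}$. The ideal $\fm$ kills $F_i/F_{i-1}$, so we may treat all variables as commuting and put $q=1$. For each $n$, \eqref{eqn:compare} is then an invertible affine change of $r$ variables over $\BZ$, which is linear unless $n=0$. For each multiset of non-zero indices $n_i$, only finitely many $W_v$ occur in the sum. Hence the resulting series is non-zero, and it acts non-trivially by Theorem \ref{thm:action}(b).
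\end{proof}

\begin{thebibliography}{MMSV}

\bibitem[AKOS]{AKOS} H. Awata, H. Kubo, S. Odake, J. Shiraishi, \emph{Quantum $W_N$ algebras and Macdonald polynomials}, Comm. Math. Phys. 179 (1996).

\bibitem[Ba]{Ba} V. Baranovsky, \emph{Moduli of sheaves on surfaces and action of the oscillator algebra}, J. Differential Geom. 55 (2000).

\bibitem[Da]{Dai} S. Dai, \emph{Algebraic cobordism and Grothendieck groups over singular schemes}, Homology Homotopy Appl. 12 (2010).

\bibitem[FF]{FF} B. Feigin, E. Frenkel, \emph{Quantum $W$--algebras and elliptic algebras}, Comm. Math. Phys. 178 (1996).

\bibitem[GT]{GT} A. Gholampour, R. P. Thomas, \emph{Degeneracy loci, virtual cycles and nested Hilbert schemes I}, Tunisian J. Math. 2 (2020).

\bibitem[Gr]{G} I. Grojnowski, \emph{Instantons and affine algebras I}, Math. Res. Lett. 3 (1996).

\bibitem[HL]{HL} D. Huybrechts, M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

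\bibitem[Ji]{J} Q. Jiang, \emph{On the Chow theory of projectivizations}, J. Inst. Math. Jussieu 22 (2023).

\bibitem[LM]{LM} M. Levine, F. Morel, \emph{Algebraic cobordism}, Springer, 2007.

\bibitem[MO]{MO} D. Maulik, A. Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).

\bibitem[MMSV]{MMSV} A. Mellit, A. Minets, O. Schiffmann, E. Vasserot, \emph{Coherent sheaves on surfaces, COHAs and deformed $W_{1+\infty}$--algebras}, arXiv:2311.13415.

\bibitem[Na]{Nak} H. Nakajima, \emph{Heisenberg algebra and Hilbert schemes of points on projective surfaces}, Ann. of Math. 145 (1997).

\bibitem[NY]{NY} H. Nakajima, K. Yoshioka, \emph{Lectures on instanton counting}, CRM Proc. Lecture Notes 38 (2004).

\bibitem[N1]{N1} A. Negu\c{t}, \emph{Moduli of flags of sheaves and their $K$--theory}, arXiv:1209.4242.

\bibitem[N2]{N2} A. Negu\c{t}, \emph{The $q$--AGT--W relations via shuffle algebras}, arXiv:1608.08613.

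\bibitem[N3]{N3} A. Negu\c{t}, \emph{Shuffle algebras associated to surfaces}, arXiv:1703.02027.

\bibitem[N4]{N4} A. Negu\c{t}, \emph{$W$--algebras associated to surfaces}, arXiv:1710.03217.

\bibitem[N5]{N5} A. Negu\c{t}, \emph{Hecke correspondences for smooth moduli spaces of sheaves}, Publ. Math. IH\'ES 135 (2022).

\bibitem[N6]{N6} A. Negu\c{t}, \emph{Rational, trigonometric, elliptic algebras and moduli spaces of sheaves on surfaces}, arXiv:2407.00522.

\bibitem[Pf]{P} C. Pfammatter, \emph{An action of the affine Yangian $Y_{t_1,t_2}(\widehat{\mathfrak{gl}}_1)$ on the cohomology of the moduli space of stable sheaves on surfaces}, arXiv:2608.27473.

\bibitem[Ri]{Ri} R. Rim\'anyi, \emph{Thom polynomials, symmetries and incidences of singularities}, Invent. Math. 143 (2001).

\bibitem[SV]{SV} O. Schiffmann, E. Vasserot, \emph{Cherednik algebras, $W$--algebras and the equivariant cohomology of the moduli space of instantons on $\BA^2$}, Publ. Math. IH\'ES 118 (2013).

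\bibitem[Vi]{V} A. Vishik, \emph{Symmetric operations in algebraic cobordism}, Adv. Math. 213 (2007).

\bibitem[YZ]{YZ} Y. Yang, G. Zhao, \emph{The cohomological Hall algebra of a preprojective algebra}, Proc. London Math. Soc. 116 (2018).

\end{thebibliography}

\end{document}
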